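\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{enumitem}
\setenumerate[1]{label={(\arabic*)}}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\lov}{\bar f}
\newcommand{\base}{\mathcal{B}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\hx}{\hat x}
\newcommand{\ha}{\hat a}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator*{\argmax}{argmax}

\title{Near-Optimal Parallel Submodular Minimization\\ via Primal-Dual Extragradient Methods}
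\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many rounds of parallel queries are needed to minimize a submodular function $f:2^{[n]}\to[-1,1]$ to additive error $\eps\ge n^{-1/3}$. Our algorithm carries the primal-dual approach to acceleration of \cite{JST22} from Euclidean space to the Lov\'asz extension on the cube.
\begin{enumerate}
\item \textbf{Minimization in few rounds.} We give a randomized algorithm using
\[
O\Big(\frac{\log n}{\eps}\Big)\text{ rounds}\qquad\text{and}\qquad O\Big(\frac{n\log^4 n}{\eps^2}\Big)\text{ queries.}
\]
To our knowledge, the best previous round bound in this range was $\tO(n^{1/3}\eps^{-2/3})$ \cite{CGJS23}. The query count matches the sequential method of \cite{ALS20}. As a consequence, integer-valued functions bounded by $M$ can be minimized exactly in $O(M\log n)$ rounds.
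\item \textbf{Lower bounds.} Every algorithm making polynomially many queries needs $\Omega(1/\eps)$ rounds when $\eps\ge(\log n/n)^{1/3}$, improving on $\tOm(\eps^{-1/2})$ \cite{CCK21}. It also needs $\Omega(\log n/\log\log n)$ rounds when $\eps=\frac18$.
\end{enumerate}
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the parallel complexity of submodular function minimization (SFM). This problem contains minimum cut and the dual of matroid intersection, and it is a common primitive in computer vision and machine learning \cite{Bac13}. In the parallel model, an algorithm submits polynomially many evaluation queries at a time, and its cost is the number of such \emph{rounds}. Exact SFM requires a nearly linear number of rounds \cite{CGJS22}, but the hard instances have values on exponentially many scales. For minimization of a bounded function to error $\eps$, the known bounds are far apart: $\tOm(\eps^{-1/2})$ rounds are necessary \cite{CCK21}, and $\tO(n^{1/3}\eps^{-2/3})$ suffice \cite{CGJS23}. They leave open whether a polynomial dependence on $n$ is needed, and what the right power of $\eps$ is. We answer both questions.

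Our starting point is the method that Jin, Sidford and Tian \cite{JST22}, extending \cite{CST21}, use to accelerate minimax and finite sum optimization. It has three steps.
\begin{enumerate}
\item Replace a smooth convex function $F$ by its conjugate representation, giving a bilinear game.
\item Regularize the dual player by $F^*$ itself, so that a dual step is one gradient evaluation.
\item Bound the interaction of the two players by divergences of the regularizer.
\end{enumerate}
The last step, called \emph{relative Lipschitzness}, rests on an inequality of the form
\begin{equation}\label{eq:key}
\ip{\nabla F(P)-\nabla F(P')}{D}\le V_{P'}(P)+L\norm{D}^2,
\end{equation}
where $V$ is the Bregman divergence of $F$ \cite[Lemma 5]{JST22}. That work treats the Euclidean norm, and remarks that its proof needs only this inequality.

SFM amounts to minimizing the Lov\'asz extension $\lov$ over $[0,1]^n$. This function is not smooth, and any fixed Euclidean norm loses a power of $n$ on the cube. We smooth $\lov$ with independent noise, and conjugate with respect to both the location of the noise \emph{and its scale in each coordinate}. This creates a second block of dual variables. Submodularity implies that \eqref{eq:key} holds locally in the norm weighted by this block, whose entries sum to $O(1)$. Sections~\ref{ssec:introub} and~\ref{ssec:introlb} describe the resulting algorithm and the lower bounds that complement it.

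\subsection{Minimization in few rounds}\label{ssec:introub}

In Section~\ref{sec:ub} we are given evaluation access to a submodular $f:2^{[n]}\to[-1,1]$. We seek an \emph{$\eps$-minimizer}, that is, a set $S$ with $f(S)\le\min f+\eps$. We say that $f$ has \emph{small marginals} if adding one element to any set changes $f$ by at most $1/n$ in absolute value.

\paragraph{Our results.} Our upper bound is the following.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:ub}]\label{thm:ubintro}
An $\eps$-minimizer can be found with constant probability in $O(\eps^{-1}\log n)$ rounds, using $O(n\eps^{-2}\log^4n)$ queries in total. If $f$ has small marginals, $O(\eps^{-1})$ rounds and $O(n\eps^{-2})$ queries suffice.
\end{theorem}

For integer-valued functions with $|f|\le M$, this gives exact minimization in $O(M\log n)$ rounds and $\tO(nM^2)$ queries (Corollary~\ref{cor:exact}).

\paragraph{Our approach.} Let $\xi$ have independent coordinates from a Student distribution, and put
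\[
F(Y,\tau):=\E\,\lov(Y_1+\tau_1\xi_1,\dots,Y_n+\tau_n\xi_n),\qquad (x,a):=\nabla F(Y,\tau).
\]
The function $F$ is jointly convex, and one round of queries estimates its gradient. Submodularity bounds the divergence of $F$ by a sum of one-coordinate divergences. For our noise, the $i$th of these is controlled by $a_i$. So $F$ is locally smooth in the norm $\sum_ia_iz_i^2$, in which the cube has constant diameter.

The weights $a$ change from step to step, which would normally destroy momentum. Here they are dual variables of the game, so we can place the term $\sum_ia_iv_i^2$ in the regularizer, where $v$ is the primal variable. The dual player responds to this term by slightly reducing the noise on coordinates where $v_i$ is large. That response pays for the change of norm.

To obtain nearly linear query complexity, we stratify each coordinate's own noise. A second use of submodularity shows that the other coordinates add only polylogarithmic variance in the weighted norm.

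\paragraph{Prior work.} A subgradient of $\lov$ takes one round to compute, so cutting plane methods use $O(n\log\frac n\eps)$ rounds \cite{LSW15}. The stochastic methods of \cite{CLSW17,ALS20} reduce the number of queries to $\tO(n\eps^{-2})$, but make them sequentially.

The closest work is by Chakrabarty, Graur, Jiang and Sidford \cite{CGJS23}. They obtain $\tO(n^{1/3}\eps^{-2/3})$ rounds with polynomially many queries, hence $\tO(n^{1/3}M^{2/3})$ rounds for exact minimization. They also give a two-round algorithm with $n^{O(M)}$ queries. Their first bound is sublinear only for $\eps>1/n$. Throughout that range, Theorem~\ref{thm:ubintro} improves it by a factor $(n\eps)^{1/3}$, up to logarithms. Their method applies to all $\ell_\infty$-Lipschitz convex functions, and for that class $\tOm(n^{1/3})$ rounds are necessary even at constant accuracy \cite{Nem94}. Round bounds polylogarithmic in $n$ were known when $f$ has a very sparse minimizer \cite{GJS23}.

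\subsection{Lower bounds}\label{ssec:introlb}

In Section~\ref{sec:lb} we show that neither factor in $\eps^{-1}\log n$ can be removed.

\paragraph{Our results.} The following bounds hold for randomized algorithms with unlimited computation.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:lb}]\label{thm:lbintro}
Finding an $\eps$-minimizer with polynomially many queries requires $\Omega(\min\{\eps^{-1},(n/\log n)^{1/3}\})$ rounds, even if $f$ has small marginals. For general $f$ and $\eps\le\frac18$, it also requires $\Omega(\log n/\log\log n)$ rounds.
\end{theorem}

For $\eps\ge(\log n/n)^{1/3}$, the round complexity is therefore $\Theta(1/\eps)$ for small marginals, and is determined within $O(\log n)$ in general. For constant $\eps\le\frac18$ it is determined within $O(\log\log n)$. We do not determine the complexity when $\eps$ is much smaller than $n^{-1/3}$.

\paragraph{Our approach.} Both constructions split the ground set into random parts, of which each round reveals only one. In the first, $\Theta(1/\eps)$ parts form a path, and the algorithm must separate the whole path from a decoy. Nested truncations hide the unexplored portion of the path while changing the function by only $O(\eps)$. In the second, the parts have geometrically decreasing weights, and a global truncation lets each part mask the later ones.

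\paragraph{Prior work.} Balkanski and Singer \cite{BS20} proved that exact SFM needs $\Omega(\log n/\log\log n)$ rounds. Chakrabarty, Chen and Khanna \cite{CCK21} proved $\tOm(n^{1/3})$. After rescaling, their instances give $\tOm(\eps^{-1/2})$. We use their framework of a hidden random partition with different functions. Hiding sets by truncation goes back to \cite{GHIM09,SF11}.

\subsection{Additional related work}

\paragraph{Coupled regularizers.} Smoothness in $\ell_\infty$ does not by itself permit dimension-free acceleration \cite{GN15}. Sherman \cite{She17} avoided this obstacle for explicit box-simplex games by weighting a primal quadratic with the dual variables; see also \cite{CST21,JT23}. Our term $\sum_ia_iv_i^2$ is modeled on his. We have no explicit matrix, and the noise scales supply the missing dual variables. Our iteration uses one gradient per step, in the optimistic style of \cite{WA18}. A parallel $1/\eps$ rate for packing and covering linear programs was recently obtained in \cite{DK26}.

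\paragraph{Randomized smoothing.} Smoothing by noise was combined with acceleration in \cite{DBW12}, with rates polynomial in the dimension. For the maximum function, \cite{ALST14,ALT15} exploit the sign pattern of the smoothed Hessian and compare its diagonal with the gradient. Lemma~\ref{lem:smooth} is a comparison of this kind.

\section{Preliminaries}\label{sec:prelims}

\paragraph{General notation.} We assume $n\ge2$, and $\tO,\tOm$ suppress logarithmic factors. Products, powers and inequalities of vectors are entrywise, and a scalar added to a vector is added to every entry. We write $t_+:=\max\{t,0\}$ and $t_-:=\max\{-t,0\}$. For $a\in\R^n_{\ge0}$, let $\norm z_a^2:=\sum_ia_iz_i^2$, and for a pair let $\norm{(z,\zeta)}_a^2:=\norm z_a^2+\norm\zeta_a^2$. For a random variable, $\norm Z_{L^k}:=(\E|Z|^k)^{1/k}$.

\paragraph{Complexity model.} The queries in a round may depend on earlier answers and on internal randomness. We count rounds and queries, and do not charge for real arithmetic or for sampling one-dimensional distributions.

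\paragraph{Divergences.} If a convex $F$ is differentiable at $P$, we write
\[
V_P(Q):=F(Q)-F(P)-\ip{\nabla F(P)}{Q-P}\ge0 .
\]

\paragraph{Submodular functions.} Let $f(i\mid S):=f(S\cup\{i\})-f(S)$. The function $f$ is submodular if $f(i\mid S)\ge f(i\mid S')$ whenever $S\subseteq S'$ and $i\notin S'$. We assume $f(\emptyset)=0$, which costs at most a factor of two in the range. The base polytope and the Lov\'asz extension are
\[
\base:=\Big\{x\in\R^n:\sum_{i\in S}x_i\le f(S)\text{ for all }S,\ \sum_{i\in[n]}x_i=f([n])\Big\},\qquad \lov(w):=\max_{x\in\base}\ip xw .
\]

\begin{fact}\label{fact:lovasz}
Let $f:2^{[n]}\to[-1,1]$ be submodular with $f(\emptyset)=0$.
\begin{enumerate}
\item If $w$ has distinct entries, $\lov$ has gradient $g(w)\in\base$ at $w$, where $g_i(w):=f(i\mid\{j:w_j>w_i\})$. Moreover $\lov(w)=\ip{g(w)}w$.
\item For $w\in[0,1]^n$, $\lov(w)=\int_0^1f(\{i:w_i>t\})\,dt$.
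\item Every $x\in\base$ has $\sum_i(x_i)_+\le1$ and $\sum_i(x_i)_-\le2$.
\item For all $w,w'\in\R^n$, $\lov(\max\{w,w'\})+\lov(\min\{w,w'\})\le\lov(w)+\lov(w')$.
\end{enumerate}
\end{fact}
\begin{proof}
Items 1 and 2 are the greedy characterization of $\lov$ \cite[Chapter 3]{Bac13}. For Item 3, apply the constraint for $S=\{i:x_i>0\}$ and use $f([n])\ge-1$. On the cube, Item 4 follows by applying submodularity to the level sets in Item 2. It extends to $\R^n$ because $\lov(\alpha w+\beta)=\alpha\lov(w)+\beta f([n])$ for scalars $\alpha\ge0$ and $\beta$.
\end{proof}

\paragraph{The noise distribution.} For an integer $k\ge1$, let $p$ be the probability density on $\R$ proportional to $(1+u^2)^{-k-1}$. Throughout, $\xi\in\R^n$ has independent coordinates with density $p$. Define the even functions
\[
q(u):=\int_u^\infty s\,p(s)\,ds,\qquad H(u):=\Pr[\xi_1>|u|].
\]
We verify the following properties in Appendix~\ref{app:noise}.

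\begin{fact}\label{fact:noise}
For every integer $k\ge1$ and every $u\in\R$:
\begin{enumerate}
\item $(1+u^2)p(u)=2k\,q(u)$, and $\E\xi_1^2\le1$.
\item $\Pr[|\xi_1|>1]\le2q(1)\le2^{-k}$, and $\E|\xi_1|^k\le2^k$.
\item $H(u)\le p(u)+\min\{q(u),2^{-k}\}$.
\end{enumerate}
\end{fact}

\section{Minimization in few rounds}\label{sec:ub}

In this section $f:2^{[n]}\to[-1,1]$ is submodular with $f(\emptyset)=0$, and we minimize $\lov$ over $[0,1]^n$. We proceed in five steps.
\begin{enumerate}
\item Section~\ref{ssec:setup} defines the smoothed function and the primal-dual game.
\item Section~\ref{ssec:algo} gives the algorithm and its gradient estimator.
\item Section~\ref{ssec:conv} proves relative Lipschitzness and derives a convergence rate.
\item Section~\ref{ssec:var} bounds the variance of the estimator.
\item Section~\ref{ssec:main} combines these bounds in Theorem~\ref{thm:ub}.
\end{enumerate}

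\subsection{Setup}\label{ssec:setup}

For $P=(Y,\tau)\in\R^n\times\R^n$, define
\[
F(P):=\E\,\lov(Y+\tau\xi),\qquad \omega:=\E\,\lov(\xi).
\]
The function $F$ is convex and positively homogeneous, and $F(Y,\tau)\ge\lov(Y)$ by Jensen's inequality. Since $\lov(v)=F(v,0)$, our problem is the game
\[
\min_{v\in[0,1]^n}\ \max_{x,a}\ \ip xv-F^*(x,a),
\]
where $F^*$ is the convex conjugate. For a step size $\eta\in(0,1]$, we use the regularizer
\begin{equation}\label{eq:reg}
r(v,x,a):=F^*(x,a)-\ip a{\tau(v)}+\frac\eta n\norm v_2^2,\qquad\text{where }\tau(v):=1+\eta(1-v^2)\in[1,2]^n .
\end{equation}

We next describe $\nabla F$. Fix $P=(Y,\tau)$ with $\tau>0$ and let $w:=Y+\tau\xi$. For $i\ne j$, define the random functions
\begin{align*}
G_i(u)&:=f\big(i\mid\{l\ne i:w_l>Y_i+\tau_iu\}\big),\\
c_{ij}(t)&:=f(i\mid S)-f(i\mid S\cup\{j\}),\quad\text{where }S:=\{l\ne i,j:w_l>t\}.
\end{align*}
The function $G_i$ is nondecreasing, is bounded by $2$ in absolute value, and does not depend on $w_i$. The function $c_{ij}=c_{ji}$ takes values in $[0,4]$ and does not depend on $w_i$ or $w_j$.

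\begin{lemma}[Dual variables]\label{lem:grad}
$F$ is differentiable at $P$, and $(x,a):=\nabla F(P)$ satisfies
\begin{equation}\label{eq:a}
x_i=\E\,G_i(\xi_i),\qquad a_i=\E\,\xi_iG_i(\xi_i)=\sum_{j\ne i}\E\Big[c_{ij}(w_j)\,q\Big(\frac{w_j-Y_i}{\tau_i}\Big)\Big].
\end{equation}
Moreover $x\in\base$, $a\ge0$ and $\norm a_1\le\omega$.
\end{lemma}
\begin{proof}
The entries of $w$ are almost surely distinct and $\lov$ is Lipschitz, so we may differentiate under the expectation. This gives $x=\E g(w)\in\base$ and $a=\E[\xi g(w)]$, where $g_i(w)=G_i(\xi_i)$. Now fix all entries of $w$ except $w_i$. As $w_i$ increases past $w_j$, the derivative $g_i(w)$ jumps by $c_{ij}(w_j)$. Hence
\begin{equation}\label{eq:hinge}
\lov(w)=(\text{an affine function of }w_i)+\sum_{j\ne i}c_{ij}(w_j)\,(w_i-w_j)_+ .
\end{equation}
Differentiating in $w_i$, multiplying by $\xi_i$ and averaging gives the last expression in \eqref{eq:a}, which is nonnegative. Finally, $\norm a_1=\E\ip{g(w)}\xi\le\E\lov(\xi)$.
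\end{proof}

\subsection{Algorithm}\label{ssec:algo}

We first define the gradient estimator. Partition $[0,\infty)$ into consecutive intervals $I_1,\dots,I_{k+1}$ so that $\pi_l:=\Pr[|\xi_1|\in I_l]$ equals $2^{-l}$ for $l\le k$, and $\pi_{k+1}=2^{-k}$. To draw a \emph{sample at $P$}, draw $w=Y+\tau\xi$. Independently, for each $l$ draw $u_l$ from the law of $|\xi_1|$ conditioned on $I_l$. The sample is $(\hx,\ha)$, where
\begin{equation}\label{eq:est}
\hx_i:=\sum_{l=1}^{k+1}\frac{\pi_l}2\big(G_i(u_l)+G_i(-u_l)\big),\qquad
\ha_i:=\sum_{l=1}^{k+1}\frac{\pi_lu_l}2\big(G_i(u_l)-G_i(-u_l)\big).
\end{equation}

\begin{algorithm}[ht]
\caption{$\textsc{Parallel-SFM}(f)$: Submodular minimization in few rounds}\label{alg:main}
\DontPrintSemicolon
\textbf{Input:} evaluation oracle for $f$\;
\textbf{Parameters:} positive integers $k,T,N$, and $\eta:=1/(288k)$\;
$v_0\gets0$, $X_0\gets0$, $Y_0\gets0$\;
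\For{$1\le t\le T$}{
$P_t\gets(Y_{t-1}+\eta v_{t-1},\ \tau(v_{t-1}))$\;
$(\hx_t,\ha_t)\gets$ average of $N$ independent samples \eqref{eq:est} at $P_t$\;
$X_t\gets X_{t-1}+\hx_t$\;
$v_t\gets\argmin_{v\in[0,1]^n}\ \ip{X_t}v+\ip{\ha_t+\frac1n}{v^2}$\;\label{line:v}
$Y_t\gets Y_{t-1}+\eta v_t$\;
}
$\bar v\gets\frac1T\sum_{t=1}^Tv_t$\;
\textbf{Return:} the set with smallest value of $f$ among $\{i:\bar v_i>s\}$, $s\in[0,1]$\;
\end{algorithm}

Line~\ref{line:v} separates into $n$ one-dimensional quadratics. With exact gradients $(x_t,a_t):=\nabla F(P_t)$, Algorithm~\ref{alg:main} alternates the regularized responses
\begin{align*}
(x_t,a_t)&=\argmax_{x,a}\ \eta\Big\langle x,\ v_{t-1}+\sum_{s<t}v_s\Big\rangle-r(v_{t-1},x,a),\\
v_t&=\argmin_{v\in[0,1]^n}\ \eta\Big\langle\sum_{s\le t}x_s,\ v\Big\rangle+r(v,x_t,a_t).
\end{align*}
The additional copy of $v_{t-1}$ is the extrapolation. As in \cite{JST22}, each dual iterate is represented by the point at which it is a gradient, so $F^*$ is never evaluated.

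\begin{lemma}[Implementation]\label{lem:impl}
A sample at $P$ satisfies $\E(\hx,\ha)=\nabla F(P)$ and $\ha\ge0$. Algorithm~\ref{alg:main} uses $T+1$ rounds and $O(nkNT)$ queries.
\end{lemma}
\begin{proof}
Unbiasedness follows from \eqref{eq:a} and the symmetry of $p$. Nonnegativity follows because $G_i$ is nondecreasing. Each value of $G_i$ takes two queries, and all queries of iteration $t$ are determined by $P_t$ and fresh randomness. The return step takes one more round and at most $n+1$ queries.
\end{proof}

\subsection{Convergence analysis}\label{ssec:conv}

Let $L:=8k$, so that $\eta=1/(36L)$. We first use submodularity to reduce a simultaneous change of all coordinates to changes of one coordinate at a time.

\begin{lemma}[Separable upper bound]\label{lem:sep}
Let $e_1,\dots,e_n$ be the standard basis. For all $w,z\in\R^n$,
\[
\lov(w+z)-\lov(w)\le\frac12\sum_{i\in[n]}\big(\lov(w+2z_ie_i)-\lov(w)\big).
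\]
\end{lemma}
\begin{proof}
Suppose $y\ge0$ or $y\le0$. Apply Item 4 of Fact~\ref{fact:lovasz} to $w+\sum_{j<i}y_je_j$ and $w+y_ie_i$, and sum over $i$. This gives $\lov(w+y)-\lov(w)\le\sum_i(\lov(w+y_ie_i)-\lov(w))$. Average this bound for $y=2z_+$ and $y=-2z_-$, and use convexity of $\lov$.
\end{proof}

\begin{lemma}[Local smoothness]\label{lem:smooth}
Let $P=(Y,\tau)$ with $\tau\ge1$, and let $(x,a)=\nabla F(P)$. If $D=(z,\zeta)$ satisfies $\norm D_\infty\le1/L$, then $V_P(P+D)\le L\norm D_a^2$.
\end{lemma}
\begin{proof}
Let $D^{(i)}:=(z_ie_i,\zeta_ie_i)$. Apply Lemma~\ref{lem:sep} at $w=Y+\tau\xi$ with displacement $z+\zeta\xi$. Taking expectations and subtracting $\ip{\nabla F(P)}D$ gives
\begin{equation}\label{eq:sepV}
V_P(P+D)\le\frac12\sum_{i\in[n]}V_P(P+2D^{(i)}).
\end{equation}

Fix $i$, condition on the entries of $w$ other than $w_i$, and use \eqref{eq:hinge}. The affine part has zero divergence. For the hinge at $w_j$ and $s\in[0,1]$, put
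\[
y(s):=Y_i-w_j+2sz_i,\quad b(s):=\tau_i+2s\zeta_i\ge\tfrac34,\quad u(s):=\frac{y(s)}{b(s)},\quad \varphi(s):=\E_{\xi_i}\big(y(s)+b(s)\xi_i\big)_+ .
\]
Then $u'=2(z_i-u\zeta_i)/b$ and $\varphi'=2z_i\Pr[\xi_i>-u]+2\zeta_iq(u)$. We use $q'(u)=-up(u)$, the Cauchy--Schwarz inequality and Item 1 of Fact~\ref{fact:noise} to obtain
\[
\varphi''=\frac{4p(u)(z_i-u\zeta_i)^2}{b}\le\frac{4(1+u^2)p(u)}{b}(z_i^2+\zeta_i^2)\le\frac{32k}3\,q(u)\,(z_i^2+\zeta_i^2).
\]
Since $q(u)$ is proportional to $(1+u^2)^{-k}$, we also have
\[
\Big|\frac{d}{ds}\ln q(u(s))\Big|=\frac{4k\,|u|\,|z_i-u\zeta_i|}{b\,(1+u^2)}\le\frac{2k(|z_i|+2|\zeta_i|)}{b}\le1 .
\]
Thus $q(u(s))\le3q(u(0))$ on $[0,1]$, and $\varphi(1)-\varphi(0)-\varphi'(0)\le16k\,q(u(0))(z_i^2+\zeta_i^2)$.

Multiply by $c_{ij}(w_j)$, sum over $j$ and take expectations. By \eqref{eq:a}, this gives $V_P(P+2D^{(i)})\le16k\,a_i(z_i^2+\zeta_i^2)$. Substituting in \eqref{eq:sepV} proves the lemma.
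\end{proof}

The next bound is the form of relative Lipschitzness that we need. The case $Q=P$ is \eqref{eq:key} in the norm $\norm\cdot_a$.

\begin{lemma}[Relative Lipschitzness]\label{lem:rl}
Let $P$ and $a$ be as in Lemma~\ref{lem:smooth}, and let $F$ be differentiable at $P'$. If $\norm{Q-D-P}_\infty\le1/L$, then
\[
\ip{\nabla F(P)-\nabla F(P')}D\le V_{P'}(Q)-V_P(Q)+L\norm{Q-D-P}_a^2 .
\]
\end{lemma}
\begin{proof}
The left side equals $V_P(Q-D)-V_P(Q)-V_{P'}(Q-D)+V_{P'}(Q)$. Drop the third term and apply Lemma~\ref{lem:smooth} to the first.
\end{proof}

We call $\sigma^2$ a \emph{variance bound} if, at every $P=(Y,\tau)$ with $\tau\in[1,2]^n$ and $(x,a)=\nabla F(P)$, a single sample satisfies
\[
\E\norm{\hx-x}^2_{1/(a+1/n)}\le\sigma^2\qquad\text{and}\qquad\E\norm{\ha-a}^2_{1/(a+1/n)}\le\sigma^2 .
\]

\begin{proposition}\label{prop:conv}
If $\sigma^2$ is a variance bound, the output $S$ of Algorithm~\ref{alg:main} satisfies
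\[
\E f(S)-\min f\le\frac{(288k+2)\,\omega+1}{T}+\frac{5\sigma^2}N .
\]
\end{proposition}
\begin{proof}
Let $Q_t:=(Y_t,\tau(v_t))$, $P_0:=Q_0$, $(x_t,a_t):=\nabla F(P_t)$ and $\ha_0:=a_0$. With these conventions, $v_t$ is the minimizer in Line~\ref{line:v} for $t=0$ as well. Put $\Delta_0=s_0=0$, and for $t\ge1$ put
\[
\Delta_t:=v_t-v_{t-1},\qquad s_t:=v_t^2-v_{t-1}^2,\qquad d_t:=s_t-\tfrac12\Delta_t^2=\tfrac12\Delta_t(v_t+3v_{t-1}).
\]
Entrywise, $|s_t|\le2|\Delta_t|$, $|d_t|\le2|\Delta_t|$ and $|\Delta_t|\le1$. We also have
\[
Q_t-Q_{t-1}=\eta(v_t,-s_t),\qquad Q_t-P_t=\eta(\Delta_t,-s_t).
\]
We track the potential
\[
\Psi_t:=F(Q_t)-\eta\ip{X_t}{v_t}-\frac\eta n\norm{v_t}_2^2 .
\]

\paragraph{Change in one step.} By the definition of the divergence,
\[
F(Q_t)-F(Q_{t-1})=\eta\ip{x_t}{v_t}-\eta\ip{a_t}{s_t}+V_{P_t}(Q_t)-V_{P_t}(Q_{t-1}).
\]
First-order optimality of $v_{t-1}$ for its quadratic objective gives
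\[
\ip{X_{t-1}}{\Delta_t}+\ip{\ha_{t-1}+\tfrac1n}{s_t}\ge\ip{\ha_{t-1}+\tfrac1n}{\Delta_t^2}.
\]
Together these imply $\Psi_t-\Psi_{t-1}\le V_{P_t}(Q_t)-V_{P_t}(Q_{t-1})+\eta\Gamma_t$, where
\begin{align*}
\Gamma_t&:=\ip{x_t-\hx_t}{v_t}-\ip{a_t}{s_t}+\ip{\ha_{t-1}}{s_t-\Delta_t^2}-\tfrac1n\norm{\Delta_t}_2^2\\
&=\ip{a_{t-1}-a_t}{d_t}-\tfrac12\norm{\Delta_t}^2_{a_{t-1}+1/n}-\tfrac12\norm{\Delta_t}^2_{a_t+1/n}\\
&\qquad+\ip{x_t-\hx_t}{v_{t-1}+\Delta_t}+\ip{\ha_{t-1}-a_{t-1}}{2v_{t-1}\Delta_t}.
\end{align*}

\paragraph{Bound on the sampling error.} Young's inequality gives
\[
\Gamma_t\le\ip{a_{t-1}-a_t}{d_t}-\tfrac14\norm{\Delta_t}^2_{a_{t-1}}-\tfrac14\norm{\Delta_t}^2_{a_t}+\mathcal E_t,
\]
where
\[
\mathcal E_t:=\ip{x_t-\hx_t}{v_{t-1}}+\norm{\hx_t-x_t}^2_{1/(a_t+1/n)}+4\norm{\ha_{t-1}-a_{t-1}}^2_{1/(a_{t-1}+1/n)} .
\]
Both $P_t$ and $v_{t-1}$ are determined before the samples of iteration $t$ are drawn. Hence the first term has mean zero, and $\E\,\mathcal E_t\le5\sigma^2/N$.

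\paragraph{Bound on the change of weights.} Apply Lemma~\ref{lem:rl} with $P=P_{t-1}$, $P'=P_t$, $Q=Q_{t-1}$ and $D=(0,\eta d_t)$. Here $Q-D-P=\eta(\Delta_{t-1},-s_{t-1}-d_t)$, whose entries are at most $4\eta\le1/L$ in absolute value. We obtain
\[
\eta\ip{a_{t-1}-a_t}{d_t}\le V_{P_t}(Q_{t-1})-V_{P_{t-1}}(Q_{t-1})+9L\eta^2\big(\norm{\Delta_{t-1}}^2_{a_{t-1}}+\norm{\Delta_t}^2_{a_{t-1}}\big).
\]
Since $9L\eta^2=\eta/4$, the preceding bounds combine to
\[
\Psi_t-\Psi_{t-1}\le B_t-B_{t-1}+\eta\,\mathcal E_t,\qquad\text{where }B_t:=V_{P_t}(Q_t)-\frac\eta4\norm{\Delta_t}^2_{a_t}.
\]
We have $B_0=0$, and Lemma~\ref{lem:smooth} gives $B_T\le(5L\eta^2-\frac\eta4)\norm{\Delta_T}^2_{a_T}\le0$. Also $\Psi_0=(1+\eta)\omega$. Summing over $t$,
\begin{equation}\label{eq:psiub}
\E\Psi_T\le(1+\eta)\omega+\frac{5\eta T\sigma^2}N .
\end{equation}

\paragraph{Bound on the output.} Let $v_\star$ be the indicator vector of a minimizer of $f$. We have $F(Q_T)\ge\lov(Y_T)=\eta T\lov(\bar v)$. Comparing $v_T$ with $v_\star$ in Line~\ref{line:v}, and using $\ha_T\ge0$, then gives
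\[
\Psi_T\ge\eta T\lov(\bar v)-\eta\big(\ip{X_T}{v_\star}+\norm{\ha_T}_1+1\big).
\]
Since $x_t\in\base$, we have $\E\ip{X_T}{v_\star}=\sum_t\E\ip{x_t}{v_\star}\le T\min f$. Moreover $\E\norm{\ha_T}_1=\E\norm{a_T}_1\le\omega$. Finally, $f(S)\le\lov(\bar v)$ by Item 2 of Fact~\ref{fact:lovasz}. Comparing with \eqref{eq:psiub} and dividing by $\eta T$ completes the proof.
\end{proof}

\subsection{Variance analysis}\label{ssec:var}

In this subsection $k=\lceil2\log_2n\rceil$, so $k\ge2$ and $2^{-k}\le n^{-2}$. Fix $P=(Y,\tau)$ with $\tau\in[1,2]^n$, let $(x,a)=\nabla F(P)$, and let $(\hx,\ha)$ be one sample. We bound the first and the $k$th moments of the error, and then interpolate.

\begin{lemma}[First moments]\label{lem:first}
For each $i$, both $\E|\hx_i-x_i|$ and $\E|\ha_i-a_i|$ are at most $14k(a_i+\frac1n)$.
\end{lemma}
\begin{proof}
Since $\ha_i\ge0$, we have $\E|\ha_i-a_i|\le2a_i$. For $\hx_i$, let $w^{(j)}$ be $w$ with its $j$th entry resampled. Jensen's inequality, followed by resampling the entries one at a time, gives
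\[
\E|\hx_i-x_i|\le\E|g_i(w)-x_i|\le\sum_{j\in[n]}\E|g_i(w)-g_i(w^{(j)})| .
\]
For $t\in\R$ write $t_j:=(t-Y_j)/\tau_j$, so that $w_j$ has density $p(t_j)/\tau_j$ at $t$. By \eqref{eq:a},
\[
a_i=\sum_{j\ne i}a_{ij},\qquad\text{where }a_{ij}:=\int\E[c_{ij}(t)]\,q(t_i)\,\frac{p(t_j)}{\tau_j}\,dt .
\]
Two independent copies of $w_j$ fall on opposite sides of $t$ with probability at most $2H(t_j)$.

Resampling $w_i$ changes $g_i$ by $c_{ij}(w_j)$ for each $w_j$ that it crosses. Items 1 and 3 of Fact~\ref{fact:noise} give $H\le(2k+1)q$. So the term $j=i$ is at most
\[
\sum_{j\ne i}\int\E[c_{ij}(t)]\,2H(t_i)\,\frac{p(t_j)}{\tau_j}\,dt\le(4k+2)\,a_i .
\]
For $j\ne i$, resampling $w_j$ changes $g_i$ by $c_{ij}(w_i)$ if it crosses $w_i$, and otherwise leaves $g_i$ unchanged. We use $H\le p+2^{-k}$, $p\le2kq$, $c_{ij}\le4$ and $\tau_j/\tau_i\le2$. The $j$th term is then at most
\[
\int\E[c_{ij}(t)]\,2H(t_j)\,\frac{p(t_i)}{\tau_i}\,dt\le8k\,a_{ij}+8\cdot2^{-k}.
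\]
The total is at most $(12k+2)a_i+8/n$.
\end{proof}

The next proof writes a random set as a union of $k$ sparser independent sets, a classical device in the study of thresholds \cite{BT87}.

\begin{lemma}[High moments]\label{lem:high}
There are $\beta_1,\dots,\beta_n>0$ with $\sum_i\beta_i\le14k$ such that $\norm{\hx_i}_{L^k}\le\beta_i$ and $\norm{\ha_i}_{L^k}\le\beta_i$ for all $i$.
\end{lemma}
\begin{proof}
Define the deterministic functions $J_i^\pm(u):=\norm{G_i(u)_\pm}_{L^k}$. Then $J_i^+$ is nondecreasing and $J_i^-$ is nonincreasing. Let $b_i:=\E[J_i^+(\xi_i)+J_i^-(\xi_i)]$. We first show that $\sum_ib_i\le3k$.

Let $\Phi_j$ be the distribution function of $w_j$, and let $w'$ have independent entries with distribution functions $\Phi_j^{1/k}$. Define $G_i'$ as we defined $G_i$, with $w'$ in place of $w$. We may realize $w$ as the entrywise maximum of $k$ independent copies of $w'$. By submodularity, $G_i(u)$ is then at most each of the $k$ corresponding copies of $G_i'(u)$. Multiplying these bounds gives
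\[
\E[G_i(u)_+^k]\le\big(\E\,G_i'(u)_+\big)^k,\qquad\text{that is,}\qquad J_i^+(u)\le\E\,G_i'(u)_+ .
\]
The density of $w_i'$ is $\frac1k\Phi_i^{1/k-1}\ge\frac1k$ times that of $w_i$. Hence $\E J_i^+(\xi_i)\le k\,\E\,g_i(w')_+$, and Item 3 of Fact~\ref{fact:lovasz} gives $\sum_i\E J_i^+(\xi_i)\le k$. Realizing $w$ instead as a minimum of $k$ independent vectors, with survival functions $(1-\Phi_j)^{1/k}$, gives $\sum_i\E J_i^-(\xi_i)\le2k$ in the same way.

Now let $Z_i:=\sum_{l\le k}\pi_l\big(G_i(u_l)_++G_i(-u_l)_-\big)$. For $l\le k$ we have $\Pr[\xi_i\in I_{l+1}]\ge\pi_l/4$, so monotonicity gives
\[
\pi_lJ_i^\pm(\pm u_l)\le4\,\E\big[J_i^\pm(\xi_i)\,\mathbf 1\{\pm\xi_i\in I_{l+1}\}\big].
\]
Minkowski's inequality, applied conditionally on the $u_l$, yields $\norm{Z_i}_{L^k}\le4b_i$.

For $u\ge0$, monotonicity of $G_i$ gives $|G_i(\pm u)|\le G_i(u)_++G_i(-u)_-$. Item 2 of Fact~\ref{fact:noise} gives $u_l\le1$ for $l\le k$, and $\E u_{k+1}^k\le2^k\,\E|\xi_1|^k\le4^k$. Using $|G_i|\le2$ for the last stratum in \eqref{eq:est}, we get
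\[
|\hx_i|\le Z_i+2\cdot2^{-k},\qquad 0\le\ha_i\le Z_i+2\cdot2^{-k}u_{k+1}.
\]
So we may take $\beta_i:=4b_i+8\cdot2^{-k}$. These sum to at most $12k+8/n\le14k$.
\end{proof}

\begin{proposition}\label{prop:var}
For $k=\lceil2\log_2n\rceil$, the number $\sigma^2=2400k^2$ is a variance bound.
\end{proposition}
\begin{proof}
Let $Z$ be $|\hx_i-x_i|$ or $|\ha_i-a_i|$, so $\norm Z_{L^k}\le2\beta_i$ by Lemma~\ref{lem:high}. Splitting on whether $Z\le4\beta_i$ shows $Z^2\le4\beta_iZ+Z^k/(4\beta_i)^{k-2}$. Lemma~\ref{lem:first} then gives
\[
\frac{\E Z^2}{a_i+1/n}\le56k\,\beta_i+16n2^{-k}\beta_i^2\le56k\,\beta_i+8\beta_i^2 .
\]
The sum over $i$ is at most $56\cdot14k^2+8(14k)^2\le2400k^2$.
\end{proof}

\subsection{Main result}\label{ssec:main}

It remains to choose the parameters.

\begin{theorem}\label{thm:ub}
Let $f:2^{[n]}\to[-1,1]$ be submodular with $f(\emptyset)=0$, and let $\eps\in(0,1)$. For suitable $k,T,N$, Algorithm~\ref{alg:main} returns $S$ with $\E f(S)\le\min f+\eps$, using
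\[
O\Big(\frac{\log n}\eps\Big)\text{ rounds}\qquad\text{and}\qquad O\Big(\frac{n\log^4n}{\eps^2}\Big)\text{ queries.}
\]
If $f$ has small marginals, the same guarantee holds with $O(1/\eps)$ rounds and $O(n/\eps^2)$ queries.
\end{theorem}
\begin{proof}
In general, take $k=\lceil2\log_2n\rceil$. Item 3 of Fact~\ref{fact:lovasz} and Item 2 of Fact~\ref{fact:noise} give
\[
\omega\le3\,\E\norm\xi_\infty\le3\big(1+2nq(1)\big)\le6 .
\]
By Propositions~\ref{prop:conv} and~\ref{prop:var}, it suffices to take $T=O(k/\eps)$ and $N=O(k^2/\eps)$.

For small marginals, take $k=1$. Then $|g_i|\le1/n$, so $\omega\le\E|\xi_1|\le1$. Also $|\hx_i|\le1/n$ and $\ha_i\le\frac1n\sum_l\pi_lu_l$. By Jensen's inequality, $\E\ha_i^2\le\E\xi_1^2/n^2\le1/n^2$. Hence $\sigma^2=1$ is a variance bound, and $T,N=O(1/\eps)$ suffice. In both cases Lemma~\ref{lem:impl} gives the stated costs.
\end{proof}

By Markov's inequality, the output is a $2\eps$-minimizer with probability at least $\frac12$. Taking the best of $\lceil\log_2\frac1\delta\rceil$ parallel runs lowers the failure probability to $\delta$ without adding rounds.

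\begin{corollary}\label{cor:exact}
An integer-valued submodular function with $|f|\le M$ can be minimized exactly, with probability at least $\frac23$, in $O(M\log n)$ rounds and $O(nM^2\log^4n)$ queries.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:ub} to $(f-f(\emptyset))/(2M)$ with $\eps=1/(6M)$. Then $f(S)-\min f$ is a nonnegative integer with mean at most $\frac13$.
\end{proof}

\section{Lower bounds}\label{sec:lb}

We prove two lower bounds by a common argument.
\begin{enumerate}
\item Section~\ref{ssec:lbsetup} gives a criterion under which each round reveals one part of a random partition.
\item Sections~\ref{ssec:lbeps} and~\ref{ssec:lbn} construct two families meeting this criterion.
\item Section~\ref{ssec:lbmain} deduces Theorem~\ref{thm:lb}.
\end{enumerate}
We use the standard fact that monotone submodular functions are closed under sums and under taking the minimum with a constant.

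\subsection{Setup}\label{ssec:lbsetup}

Let $1\le K\le n/2$ be an integer, and let $m:=\lfloor n/(2K)\rfloor\ge n/(4K)$. Draw a uniformly random partition of $[n]$ into parts $A_1,\dots,A_K$ of size $m$ and a \emph{decoy} $A_{K+1}$ of size $n-Km\ge n/2$. Write $U_j:=[n]\setminus(A_1\cup\dots\cup A_j)$.

\begin{lemma}[One part per round]\label{lem:hybrid}
Let $f$ be determined by the partition. Suppose that for each $0\le j<K$ some sets are designated \emph{$j$-good}, depending on the partition, and that the following hold.
\begin{enumerate}
\item Conditioned on any $A_1,\dots,A_j$, each fixed set fails to be $j$-good with probability at most $\nu$.
\item There is a function $f_j$, determined by $A_1,\dots,A_{j+1}$, which equals $f$ on all $j$-good sets.
\item No $(K-1)$-good set is an $\eps$-minimizer of $f$.
\end{enumerate}
Then an algorithm using at most $K-1$ rounds and $N_{\rm tot}$ queries outputs an $\eps$-minimizer with probability at most $(N_{\rm tot}+1)\nu$.
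\end{lemma}
\begin{proof}
Fix the algorithm's randomness. We may assume it respects its budget on every sequence of answers. Treat its output as a query in round $K$. Consider a simulated run in which the queries of round $j+1$ are answered by $f_j$. In this run, the queries of round $j+1$ are determined by $A_1,\dots,A_j$. So, except with probability $(N_{\rm tot}+1)\nu$, they are $j$-good for every $j$. In that event, induction on the round shows that the true run equals the simulated run. Its output is then $(K-1)$-good.
\end{proof}

\subsection{Dependence on the accuracy}\label{ssec:lbeps}

Let $\delta:=1/(500K)$. Define
\[
E_j:=A_j\cup A_{j+1}\ \ (1\le j<K),\qquad E_K:=A_K,\qquad E_{K+1}=E_{K+2}:=A_{K+1}.
\]
For $1\le j\le K+3$, let $W_j:=\sum_{l\ge j}|E_l|$ and $\theta_j:=\frac12-2\delta W_j/n$. For $j\le K$ we have
\begin{equation}\label{eq:suffix}
\sum_{l\ge j}|S\cap E_l|=|S\cap A_j|+2|S\cap U_j|,
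\end{equation}
and so $n\le W_j\le2n$. The thresholds $\theta_j$ increase with $j$ and lie in $[\frac12-4\delta,\frac12]$. Starting from $R_{K+3}:=0$, define
\[
C_j(S):=\min\{|S\cap E_j|,\ (\tfrac12+2\delta)|E_j|\},\qquad R_j(S):=\min\{C_j(S)+R_{j+1}(S),\ \theta_jW_j\}.
\]
Each $R_j$ is monotone and submodular, and unrolling the recursion gives
\begin{equation}\label{eq:unroll}
R_j(S)=\min_{j\le l\le K+3}\Big\{\sum_{i=j}^{l-1}C_i(S)+\theta_lW_l\Big\}.
\end{equation}
Our first family is
\begin{equation}\label{eq:hard1}
f:=\frac h{3n},\qquad\text{where }h(S):=2R_1(S)-\Big(2-\frac mn\Big)|S| .
\end{equation}
Every element lies in at most two of the sets $E_j$, so by \eqref{eq:unroll} the marginals of $R_1$ lie in $[0,2]$. Hence $f$ is submodular, has small marginals, and satisfies $f(\emptyset)=0$ and $|f|\le1$.

The \emph{density} of $S$ in $A$ is $|S\cap A|/|A|$. Call $S$ \emph{$j$-good} if its density in each of $A_{j+1},\dots,A_{K+1}$ is within $\delta/2$ of its density in $U_j$.

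\begin{lemma}[Hiding]\label{lem:hide}
If $1\le j\le K$ and $S$ is $(j-1)$-good, then
\[
R_j(S)=\min\{|S\cap A_j|+2|S\cap U_j|,\ \theta_jW_j\}.
\]
\end{lemma}
\begin{proof}
Let $\rho:=\sum_{l\ge j}|S\cap E_l|/W_j$. By \eqref{eq:suffix}, we must show $R_j(S)=W_j\min\{\rho,\theta_j\}$. The upper bound follows from the terms $l=j$ and $l=K+3$ of \eqref{eq:unroll}. For the lower bound, note that the density of $S$ in each $E_i$ with $i\ge j$ is within $\delta$ of $\rho$. Fix $l$, and put $\alpha:=W_j-W_l$ and $\beta:=W_l$.

Suppose $\rho\ge\frac12+\delta$. Then $C_i(S)\ge|E_i|/2$ for all $i\ge j$. So the $l$th term is at least $\alpha/2+\theta_l\beta\ge\theta_jW_j$.

Otherwise $C_i(S)=|S\cap E_i|$ for all $i\ge j$. The deviations $|S\cap E_i|-\rho|E_i|$ sum to zero, so
\[
\sum_{i=j}^{l-1}C_i(S)\ge\rho\alpha-\delta\min\{\alpha,\beta\}.
\]
Since $\max\{\alpha,\beta\}\ge W_j/2\ge n/2$, we also have
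\[
\theta_l\beta=\theta_j\beta+\frac{2\delta\alpha\beta}n\ge\theta_j\beta+\delta\min\{\alpha,\beta\}.
\]
So the $l$th term is at least $\rho\alpha+\theta_j\beta\ge W_j\min\{\rho,\theta_j\}$.
\end{proof}

\begin{lemma}[Gap]\label{lem:gap}
Every $(K-1)$-good set $S$ has $f(S)>\min f+1/(48K)$.
\end{lemma}
\begin{proof}
By \eqref{eq:unroll} and $W_1\le2n$, the difference $R_1(S)-\sum_j\min\{|S\cap E_j|,|E_j|/2\}$ lies in $[-8\delta n,4\delta n]$ for every $S$. With \eqref{eq:suffix} for $j=1$, this gives $-16\delta n\le h-h^\circ\le8\delta n$, where
\[
h^\circ(S):=\sum_{j=1}^{K+2}\min\{|S\cap E_j|,\ |E_j\setminus S|\}-|S\cap A_1|+\frac mn|S| .
\]
We have $h^\circ(A_1\cup\dots\cup A_K)=-m+Km^2/n\le-m/2$.

Next, let $S'$ be a union of parts containing both or neither of $A_K$ and $A_{K+1}$. We claim $h^\circ(S')\ge0$. This is clear if $S'$ omits $A_1$. If $S'$ contains $A_1$ but omits another $A_l$ with $l\le K$, then some $E_j$ contributes $m$. In the remaining case $S'=[n]$ and $h^\circ(S')=0$.

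Now view $h^\circ$ as a concave function of the $K+1$ densities, defined on $[0,1]^{K+1}$. The sets $S'$ are the vertices of the slice on which the last two densities agree. So $h^\circ\ge0$ on that slice. Changing the density in $A_l$ by $s$ changes $h^\circ$ by at most $3|A_l||s|$. Hence a $(K-1)$-good set has $h^\circ(S)\ge-\frac32\delta n$, and
\[
h(S)-\min h\ge\frac m2-26\delta n\ge\frac n{8K}-\frac{26n}{500K}>\frac n{16K}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lbeps}
The family \eqref{eq:hard1} meets the conditions of Lemma~\ref{lem:hybrid} with $\eps=1/(48K)$ and $\nu=2(K+1)\exp(-n/(2\cdot10^6K^3))$.
\end{proposition}
\begin{proof}
Given $A_1,\dots,A_j$, each later part is a uniformly random subset of $U_j$ of a fixed size at least $m$. Hoeffding's inequality for sampling without replacement \cite{Hoe63} bounds the failure probability by $2(K+1)\exp(-m\delta^2/2)\le\nu$. This is the first condition.

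For the second, define $f_j$ by replacing $R_{j+1}$ in the recursion with the formula of Lemma~\ref{lem:hide}. That formula and $C_1,\dots,C_j$ depend only on $A_1,\dots,A_{j+1}$. The third condition is Lemma~\ref{lem:gap}.
\end{proof}

\subsection{Dependence on the dimension}\label{ssec:lbn}

Let $\lambda_l:=n^{-1/2}(32K^2)^{1-l}$ for $l\in[K]$. Our second family is
\begin{equation}\label{eq:hard2}
f(S):=\min\Big\{1,\ \sum_{l=1}^K\psi_l(S)\Big\}-\frac{|S|}n,\qquad
\psi_l(S):=\lambda_l|S\setminus U_l|+\min\Big\{\lambda_l|S\cap U_l|,\ \frac1{4K}\Big\}.
\end{equation}
This function is submodular, with $f(\emptyset)=0$ and $|f|\le1$. We now call $S$ \emph{$j$-good} if
\[
\text{(a)}\ \ \lambda_{j+1}|S\cap A_{j+1}|\ge1\qquad\text{or}\qquad\text{(b)}\ \ \lambda_{j+1}|S\cap U_j|\le8K .
\]

\begin{proposition}\label{prop:lbn}
If $\lambda_K\ge128K/n$, the family \eqref{eq:hard2} meets the conditions of Lemma~\ref{lem:hybrid} with $\eps=\frac18$ and $\nu=\exp(-\sqrt n/4)$.
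\end{proposition}
\begin{proof}
Condition on $A_1,\dots,A_j$, and suppose (b) fails. Then $|S\cap A_{j+1}|$ is hypergeometric with mean at least $|S\cap U_j|/(4K)>2/\lambda_{j+1}\ge2\sqrt n$. By the multiplicative Chernoff bound, which also holds without replacement \cite{Hoe63}, (a) fails with probability at most $\nu$.

Define $f_j$ by replacing $\psi_l(S)$ with $\lambda_l|S|$ for all $l\ge j+2$. It depends only on $A_1,\dots,A_{j+1}$. In case (a) we have $\psi_{j+1}(S)\ge1$, so both $f(S)$ and $f_j(S)$ equal $1-|S|/n$. In case (b), every $l\ge j+2$ has $\lambda_l|S\cap U_l|\le8K/(32K^2)=1/(4K)$. So $\psi_l(S)=\lambda_l|S|$, and again $f(S)=f_j(S)$.

Finally, $f(A_{K+1})\le\frac14-\frac12=-\frac14$. Let $S$ be $(K-1)$-good. In case (a), $f(S)\ge0$. In case (b), since $\lambda_K\ge1/n$,
\[
f(S)\ge\min\{1,\ \lambda_K|S\setminus U_{K-1}|\}-\frac{|S|}n\ge-\frac{|S\cap U_{K-1}|}n\ge-\frac{8K}{n\lambda_K}\ge-\frac1{16}.
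\]
In both cases $f(S)>\min f+\frac18$.
\end{proof}

\subsection{Main result}\label{ssec:lbmain}

Choosing $K$ in the two constructions gives the following.

\begin{theorem}\label{thm:lb}
For every $C\ge1$ there is $c>0$ such that the following holds for all sufficiently large $n$ and all $\eps\in(0,\frac18]$. Suppose a randomized algorithm makes at most $n^C$ queries and, for every submodular $f:2^{[n]}\to[-1,1]$, outputs an $\eps$-minimizer with probability at least $\frac12$. Then its number of rounds is at least
\[
\Big\lfloor c\min\Big\{\frac1\eps,\ \Big(\frac n{\log n}\Big)^{1/3}\Big\}\Big\rfloor\qquad\text{and at least}\qquad\Big\lfloor\frac{c\log n}{\log\log n}\Big\rfloor .
\]
The first bound holds even if the algorithm need only succeed on functions with small marginals.
\end{theorem}
\begin{proof}
Let $K$ be either displayed quantity; we may assume $K\ge1$. For the first, a sufficiently small $c$ gives $\eps\le1/(48K)$ and $\nu\le n^{-C-1}$ in Proposition~\ref{prop:lbeps}. For the second, a sufficiently small $c$ gives $128K(32K^2)^{K-1}\le\sqrt n$. So Proposition~\ref{prop:lbn} applies, and again $\nu\le n^{-C-1}$ for large $n$.

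In either case, Lemma~\ref{lem:hybrid} shows that an algorithm with fewer than $K$ rounds succeeds with probability at most $2/n$, averaged over the partition. Hence it succeeds with probability less than $\frac12$ on some function in the family.
\end{proof}

\begin{thebibliography}{CLSW17}\small
\bibitem[ALS20]{ALS20} B.~Axelrod, Y.~P. Liu, and A.~Sidford. Near-optimal approximate discrete and continuous submodular function minimization. In \emph{SODA}, 2020.
\bibitem[ALST14]{ALST14} J.~Abernethy, C.~Lee, A.~Sinha, and A.~Tewari. Online linear optimization via smoothing. In \emph{COLT}, 2014.
\bibitem[ALT15]{ALT15} J.~Abernethy, C.~Lee, and A.~Tewari. Fighting bandits with a new kind of smoothness. In \emph{NeurIPS}, 2015.
\bibitem[Bac13]{Bac13} F.~Bach. Learning with submodular functions: a convex optimization perspective. \emph{Foundations and Trends in Machine Learning}, 6(2--3), 2013.
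\bibitem[BS20]{BS20} E.~Balkanski and Y.~Singer. A lower bound for parallel submodular minimization. In \emph{STOC}, 2020.
\bibitem[BT87]{BT87} B.~Bollob\'as and A.~Thomason. Threshold functions. \emph{Combinatorica}, 7, 1987.
\bibitem[CCK21]{CCK21} D.~Chakrabarty, Y.~Chen, and S.~Khanna. A polynomial lower bound on the number of rounds for parallel submodular function minimization. In \emph{FOCS}, 2021.
\bibitem[CGJS22]{CGJS22} D.~Chakrabarty, A.~Graur, H.~Jiang, and A.~Sidford. Improved lower bounds for submodular function minimization. In \emph{FOCS}, 2022.
\bibitem[CGJS23]{CGJS23} D.~Chakrabarty, A.~Graur, H.~Jiang, and A.~Sidford. Parallel submodular function minimization. In \emph{NeurIPS}, 2023.
\bibitem[CLSW17]{CLSW17} D.~Chakrabarty, Y.~T. Lee, A.~Sidford, and S.~C. Wong. Subquadratic submodular function minimization. In \emph{STOC}, 2017.
\bibitem[CST21]{CST21} M.~B. Cohen, A.~Sidford, and K.~Tian. Relative Lipschitzness in extragradient methods and a direct recipe for acceleration. In \emph{ITCS}, 2021.
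\bibitem[DBW12]{DBW12} J.~C. Duchi, P.~L. Bartlett, and M.~J. Wainwright. Randomized smoothing for stochastic optimization. \emph{SIAM Journal on Optimization}, 22(2), 2012.
\bibitem[DK26]{DK26} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
\bibitem[GHIM09]{GHIM09} M.~X. Goemans, N.~J.~A. Harvey, S.~Iwata, and V.~Mirrokni. Approximating submodular functions everywhere. In \emph{SODA}, 2009.
\bibitem[GJS23]{GJS23} A.~Graur, H.~Jiang, and A.~Sidford. Sparse submodular function minimization. In \emph{FOCS}, 2023.
\bibitem[GN15]{GN15} C.~Guzm\'an and A.~Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. \emph{Journal of Complexity}, 31(1), 2015.
\bibitem[Hoe63]{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association}, 58, 1963.
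\bibitem[JST22]{JST22} Y.~Jin, A.~Sidford, and K.~Tian. Sharper rates for separable minimax and finite sum optimization via primal-dual extragradient methods. In \emph{COLT}, 2022. Lemma numbers refer to the arXiv version.
\bibitem[JT23]{JT23} A.~Jambulapati and K.~Tian. Revisiting area convexity: faster box-simplex games and spectrahedral generalizations. In \emph{NeurIPS}, 2023.
\bibitem[LSW15]{LSW15} Y.~T. Lee, A.~Sidford, and S.~C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.
\bibitem[Nem94]{Nem94} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{Journal of Complexity}, 10(4), 1994.
\bibitem[SF11]{SF11} Z.~Svitkina and L.~Fleischer. Submodular approximation: sampling-based algorithms and lower bounds. \emph{SIAM Journal on Computing}, 40(6), 2011.
\bibitem[She17]{She17} J.~Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. In \emph{STOC}, 2017.
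\bibitem[WA18]{WA18} J.-K. Wang and J.~Abernethy. Acceleration through optimistic no-regret dynamics. In \emph{NeurIPS}, 2018.
\end{thebibliography}

\appendix
\section{Facts about the noise distribution}\label{app:noise}

\begin{proof}[Proof of Fact~\ref{fact:noise}]
Let $\kappa:=\int(1+u^2)^{-k-1}du$ be the normalizing constant of $p$. Since $1+u^2\le e^{u^2}$, we have $\kappa\ge\sqrt{\pi/(k+1)}\ge1/k$.

For Item 1, direct integration gives $q(u)=(1+u^2)^{-k}/(2k\kappa)$, which is the stated identity. Integration by parts then gives $\E\xi_1^2=\int q=(1+\E\xi_1^2)/(2k)$. Hence $\E\xi_1^2=1/(2k-1)\le1$.

For Item 2,
\[
\Pr[|\xi_1|>1]\le\E\big[|\xi_1|\,\mathbf 1\{|\xi_1|>1\}\big]=2q(1)=\frac{2^{-k}}{k\kappa}\le2^{-k}.
\]
Using $|u|\le(1+u^2)/2$, we also get $\E|\xi_1|^k\le2^{-k}\pi/\kappa\le2^{-k}\pi k\le2^k$.

For Item 3, let $b:=\max\{|u|,1\}$. Since $p$ decreases on $[0,\infty)$, we have $\int_{|u|}^bp\le p(u)$. Since $b\ge1$, we have $\int_b^\infty p\le q(b)\le\min\{q(u),2^{-k}\}$. Adding these two bounds proves the claim.
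\end{proof}

\end{document}
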